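\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\tsc}{\textsc}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Av}{\mathsf{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title{Perfectly Sampling $k\ge(1+\delta)\Delta$-Colorings in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
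\maketitle

\begin{abstract}
For every fixed $\delta>0$, we give an algorithm that returns an \emph{exactly} uniform proper $k$-coloring of any $n$-vertex graph of maximum degree $\Delta$, for any $k\ge(1+\delta)\Delta$, in expected time $n\Delta(\log nk)^{O_\delta(1)}$. No lower bound on $\Delta$ is required, so on graphs of bounded degree this covers every $k\ge\Delta+1$. With no bound on the degree, we show that $k\ge\Delta+1$ colors suffice for perfect sampling in polynomial time. Earlier bounds were $k\ge(5/2+o(1))\Delta$ in nearly linear time, and $k\ge\Delta+2$ in time quadratic in $n$.

The sampler runs a nested block dynamics for logarithmically many steps at each level, and removes the remaining bias with a slow procedure that is rarely called. Our main contribution is to write this bias as an efficiently computable weight that is small on \emph{every} trajectory of the chain. The input from the theory of colorings is a spectral inequality from Mizgerd's recent proof of Jerrum's conjecture.
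\end{abstract}

\section{Introduction}\label{sec:intro}
A \emph{proper $k$-coloring} of a graph $G=(V,E)$ gives each vertex a color from $[k]=\{1,\dots,k\}$ so that adjacent vertices receive different colors. If $G$ has maximum degree $\Delta$, the greedy algorithm finds one whenever $k\ge\Delta+1$, and the clique $K_{\Delta+1}$ shows that fewer colors need not suffice. We ask how quickly one can generate a proper coloring whose distribution is exactly uniform.

\subsection{Approximate and perfect sampling of colorings}
The standard approximate sampler is the Glauber dynamics, which repeatedly gives a random vertex a random available color. Jerrum \cite{Jer95} proved rapid mixing for $k>2\Delta$ and conjectured it for $k\ge\Delta+2$. The ratio $2$ was lowered to $11/6$ by Vigoda \cite{Vig00}, to $1.809$ for large $\Delta$ by Carlson and Vigoda \cite{CV25}, and further in \cite{LO26,Yan26}. Very recently, Boban et al.\ \cite{BCF26} proved $O(n\log n)$ mixing for $k\ge(1+\delta)\Delta$ and $\Delta\ge\Delta_0(\delta)$. Mizgerd \cite{Miz26} proved the full conjecture, with relaxation time $O(n\Delta^{O(1)})$; he reports an independent proof by Shao and Shi. In the other direction, sampling is NP-hard for even $k$ with $4\le k<\Delta$ \cite{GSV15}.

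Fast \emph{perfect} samplers have needed many more colors. Huber \cite{Hub98} combined Coupling from the Past \cite{PW96} with bounding chains to handle about $\Delta^2$ colors. Bhandari and Chakraborty \cite{BC20} reached $k>3\Delta$. Jain, Sah, and Sawhney \cite{JSS21} reached $k\ge(8/3+o(1))\Delta$, in expected time $\tilde O(n\Delta^2\log k)$. Ding, Liu, Yin, and Zhou \cite{DLYZ25} then reached $k\ge(5/2+o(1))\Delta$, and showed that contractive bounding chains can do no better. Other methods give time linear in $n$ for $k>3.637\Delta+1$ \cite{BH25} and local sampling for $k\ge65\Delta$ \cite{LWY26}.

There are also general routes to exactness. G\"obel, Liu, Manurangsi, and Pappik \cite{GLMP24} turn rapidly mixing chains into perfect samplers, so that \cite{Miz26} yields a perfect sampler for $k\ge\Delta+2$. Their reduction needs an exponentially small error, and so takes order $n^2$ updates even when the mixing time is $O(n\log n)$. The linear time samplers of \cite{FGY22,AJ22} need strong spatial mixing and subexponential growth of the graph. That of Liu, Wang, Yin, and Zhou \cite{LWYZ26} needs coupling independence, and is stated for positive weights and a fixed number of spins. To our knowledge, coupling independence for colorings of general graphs is not known below about $1.809\Delta$ \cite{CV25,CFG25}.

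\subsection{Our results}
Our main result lowers the ratio for nearly linear time perfect sampling to any constant larger than $1$.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are a constant $C=C(\delta)$ and a randomized algorithm with the following property. Given an $n$-vertex graph of maximum degree $\Delta\ge1$ and an integer $k\ge(1+\delta)\Delta$, it returns an exactly uniform proper $k$-coloring in expected time at most $Cn\Delta(\log nk)^{C}$.
\end{theorem}

Taking $\delta=1/\Delta$ gives nearly linear time for \emph{all} $k\ge\Delta+1$ when $\Delta$ is fixed. This includes $k=\Delta+1$, where the Glauber dynamics need not be irreducible. As a subroutine we use the following slower sampler, whose guarantee is uniform in $\Delta$.

\begin{theorem}\label{thm:poly}
There is a randomized algorithm which, given an $n$-vertex graph of maximum degree $\Delta$ and any $k\ge\Delta+1$, returns an exactly uniform proper $k$-coloring in expected time $n^2k^3(\log nk)^{O(1)}$. The implied constant is absolute.
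\end{theorem}

\begin{remark}
Theorem~\ref{thm:poly} is a short extension of \cite{Miz26} and \cite{GLMP24}, and most of our work goes into Theorem~\ref{thm:main}. Both proofs apply to list colorings (Lemma~\ref{lem:reduction} and Proposition~\ref{prop:slow}). The exponent $C(\delta)$ is very large. We do not obtain nearly linear time when $\Delta\to\infty$ and $k/\Delta\to1$ together; see Section~\ref{sec:conclusion}.
\end{remark}

\subsection{Organization}
Section~\ref{sec:nested} describes \tsc{PerfectSampler} and reduces Theorem~\ref{thm:main} to two procedures, \tsc{SparseSampler} and \tsc{Correct}. Section~\ref{sec:overview} describes \tsc{Correct}, states the main technical result (Proposition~\ref{prop:transfer}), and discusses the ideas behind it. Section~\ref{sec:routines} constructs the two auxiliary samplers and proves Theorem~\ref{thm:poly}. Section~\ref{sec:analysis} proves Proposition~\ref{prop:transfer} and then Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} lists open problems, and Appendix~\ref{app:factory} contains two lemmas on exact simulation.

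\section{Pinnings and nested block dynamics}\label{sec:nested}
\subsection{Instances and pinnings}
An \emph{instance} $I=(G,L)$ is a graph $G=(V,E)$ with lists $L(v)\subseteq[k]$. It has \emph{slack} $s$, a positive integer, if
\[|L(v)|\ge\deg(v)+s\qquad\text{for all }v\in V.\]
All our instances have slack at least $1$, so all degrees are less than $k$. We assume $k\ge3$, since otherwise the degrees are at most $1$ and sampling is trivial. For a positive integer $r$, an \emph{$r$-instance} is an instance with slack $s\ge k/r$.

Let $\Omega$ be the set of proper colorings from the lists, and $\mu$ the uniform distribution on $\Omega$. For $x\in\Omega$, let $A_v(x)=L(v)\setminus x(N(v))$ be the set of colors available at $v$, so that $|A_v(x)|\ge s$. We write $x^{v\to c}$ for $x$ with $v$ recolored $c$.

For $S\subseteq V$, let $\mu^{x_S}$ be $\mu$ conditioned to agree with $x$ on $S$. We call it a \emph{pinning} of $\mu$ with \emph{free set} $V\setminus S$. On the free set it is uniform over the colorings of the instance $I^{x_S}$, which has graph $G-S$ and lists $L(v)\setminus x(N(v)\cap S)$. This instance again has slack $s$. Thus every statement about $r$-instances also applies to their pinnings.

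Throughout, $r$ is fixed, instances have at most $n$ vertices, and implied constants may depend on $r$ unless we say otherwise. ``Polynomial'' means $(nk)^{O(1)}$. Algorithms use fair random bits, and we count bit operations on a random access machine.

\begin{lemma}\label{lem:marginal}
In an $r$-instance, let $q(v,c)$ be the probability that no neighbor of $v$ has color $c$ in a uniform coloring of $(G-v,L)$. Put $\kappa=3^{-r}$. Then for $c\in L(v)$,
\begin{equation}\label{eq:marginal}
\mu(X_v=c)=\frac{q(v,c)}{\sum_{c'\in L(v)}q(v,c')},\qquad \frac{\kappa}{k}\le\mu(X_v=c)\le\frac1s.
\end{equation}
\end{lemma}
\begin{proof}
The identity follows by counting the extensions of colorings of $G-v$. The upper bound holds conditionally on all other colors. In $G-v$, each neighbor of $v$ always has at least $s+1$ available colors. Hence $q(v,c)\ge(1-\frac1{s+1})^{\deg v}\ge e^{-k/s}\ge\kappa$.
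\end{proof}

\subsection{Nested block dynamics}
A \emph{$\theta$-subset} of $V$ contains each vertex independently with probability $\theta$. Let $K$ be the Markov kernel that, from $x$, draws a $\theta$-subset $S$ and moves to a sample from $\mu^{x_S}$. It preserves $\mu$. One step of $K$ requires a sample from a sparser instance, so it can be implemented recursively, as in Algorithm~\ref{alg:main}. Recursive block dynamics were used for approximate sampling by Chen and Feng \cite{CF25}, and a version with random subsets appears in \cite{LWYZ26}.

\begin{algorithm}[ht]
\caption{$\tsc{PerfectSampler}(I,D)$, with parameters $\theta,\epsilon,t$.}\label{alg:main}
\If{$D=0$ or $I$ has no vertices}{\Return $\tsc{SparseSampler}(I)$\;}
$x\leftarrow$ a greedy coloring of $I$\;
With probability $\epsilon$, \Return $\tsc{Correct}(I,x)$\;
\For{$j=1,\dots,t$}{
 draw a $\theta$-subset $S$ of $V$\;
 $x_{V\setminus S}\leftarrow\tsc{PerfectSampler}(I^{x_S},D-1)$\;
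}
\Return $x$\;
\end{algorithm}

For a graph $G$ and $z>0$, let $\mathrm{Paths}(G,z)=\sum_{j\ge0}p_jz^j$, where $p_j$ is the number of sequences of $j+1$ distinct vertices in which consecutive vertices are adjacent.

\begin{lemma}\label{lem:reduction}
Suppose that there are constants $\theta\in(0,1)$ and $C_*\ge1$, and parameters $\epsilon\in(0,1)$ and $t=O(\log nk)$, such that the following hold for every $r$-instance $I$.
\begin{enumerate}[(P1)]
\item $\tsc{SparseSampler}(I)$ returns a sample from $\mu$ in expected time at most
\[(\Delta+1)(\log nk)^{O(1)}\,\mathrm{Paths}(G,C_*/s).\]
\item For $x\in\Omega$, $\tsc{Correct}(I,x)$ runs in expected time $O(1/\epsilon)$, and the law $\rho$ of its output satisfies $\mu=(1-\epsilon)K^t(x,\cdot)+\epsilon\rho$.
\end{enumerate}
Let $D$ be the least integer with $(1-\theta)^D\le1/(2C_*r)$. Then $\tsc{PerfectSampler}(I,D)$ returns a sample from $\mu$ in expected time $nk(\log nk)^{O(1)}$.
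\end{lemma}
\begin{proof}
By induction on the depth, each pass through the loop is an exact step of $K$. So (P2) shows that the output has law $\mu$.

There are at most $(t+1)^D=(\log nk)^{O(1)}$ calls. Apart from its recursive calls, a call of positive depth takes expected time $nk(\log nk)^{O(1)}$; of this, \tsc{Correct} accounts for $\epsilon\cdot O(1/\epsilon)$. The vertex set $U$ of any given call of depth $0$ is a $p$-subset of $V$, where $p=(1-\theta)^D$. The bound in (P1) does not depend on the lists, and
\[\E\,\mathrm{Paths}(G[U],C_*/s)\le n\sum_{j\ge0}(C_*pk/s)^j\le2n.\qedhere\]
\end{proof}

\section{Overview of \tsc{Correct}}\label{sec:overview}
\subsection{Notation}
A vector $b\in\R^{V\times[k]}$ has blocks $b_v\in\R^k$, and defines the \emph{linear function}
\[\ell_b(x)=\sum_{v\in V}b_v(x_v).\]
We write $\|\cdot\|$ for the Euclidean norm of vectors and the operator norm of matrices, and $|b|\in\R^V$ for the vector with entries $\|b_v\|$. For a function $f$ on $\Omega$ we write $\nu(f)=\E_\nu f$ and $Kf(x)=\sum_yK(x,y)f(y)$.

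\subsection{Bounded unbiased estimators}
We will need matrices that we cannot compute exactly. A matrix $M$ of polynomial dimensions, specified by some input, is \emph{estimable} if in expected polynomial time one can generate a random integer matrix with mean $M$ and polynomially bounded entries. Rational entries do just as well, because they can be rounded at random without changing the mean. The next two lemmas are proved in Appendix~\ref{app:factory}. The first is a standard Bernoulli factory \cite{NP05,Hub16}.

\begin{lemma}\label{lem:factory}
Let $a\ge1$ and $\eta\in(0,1)$ be rational. Given a coin of unknown bias $p$ with $ap\le1-\eta$, one can flip a coin of bias $ap$ using $O(a/\eta^2)$ flips in expectation. The expected additional work is $O(a/\eta^2)$ times a polynomial in the bit lengths of $a$ and $\eta$.
\end{lemma}

\begin{lemma}\label{lem:estimable}
Let $M$ be estimable and $\|M\|\le\lambda$, where $\lambda$ is a known rational with $O(\log nk)$ bits.
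\begin{enumerate}[(a)]
\item For any rational $\eta>0$ with $O(\log nk)$ bits, one can generate in expected polynomial time a rational matrix $\hat M$, with entries of $O(\log nk)$ bits, such that $\E\hat M=M$ and $\|\hat M\|\le\lambda+\eta$ \emph{always}.
\item If $M$ is square and $\lambda<1$, then $(\mathrm{Id}-M)^{-1}$ is estimable.
\end{enumerate}
\end{lemma}

\subsection{Our construction of \tsc{Correct}}
The correction in \cite{GLMP24} computes the law of the approximate sampler by brute force. That takes exponential time, which forces $\epsilon$ to be exponentially small and $t$ to be of order $n$. To allow $t=O(\log nk)$ we need a correction that runs in polynomial time. It comes from the following proposition, which carries a linear perturbation of a pinning through one step of $K$ and shrinks it.

\begin{proposition}\label{prop:transfer}
There is a rational $\theta=\theta(r)\in(0,1)$ such that every $r$-instance admits matrices $\Lambda(U,x,S)$ acting on $\R^{V\times[k]}$, indexed by $U,S\subseteq V$ and $x\in\Omega$, with the following properties.
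\begin{enumerate}[(T1)]
\item Let $\nu$ be a pinning of $\mu$ with free set $U$. Let $X\sim\nu$, and let $S$ be an independent $\theta$-subset of $V$. Then for all $f$ and $b$,
\[\Cov_\nu(Kf,\ell_b)=\E\big[\Cov_{\mu^{X_S}}(f,\ell_{\Lambda(U,X,S)b})\big].\]
\item $\|\Lambda(U,x,S)\|\le1/4$ for all $U,x,S$.
\item $\Lambda(U,x,S)$ is estimable.
\end{enumerate}
\end{proposition}

Write $V=\{v_1,\dots,v_p\}$. Given $x\in\Omega$, let $\mu_i$ be $\mu$ conditioned to agree with $x$ on $v_1,\dots,v_i$. Thus $\mu_0=\mu$, and $\mu_p$ is the point mass at $x$. For $0\le i<p$, let $b^{(i)}$ be the vector whose only nonzero entry is $1/\mu_i(X_{v_{i+1}}=x_{v_{i+1}})$, in position $(v_{i+1},x_{v_{i+1}})$. Then
\begin{equation}\label{eq:start}
\mu_{i+1}(g)-\mu_i(g)=\Cov_{\mu_i}(g,\ell_{b^{(i)}})\quad\text{for all }g,\qquad\|b^{(i)}\|\le k/\kappa.
\end{equation}
Set $\lambda_i=1-\epsilon(i+1)/p$. The procedure \tsc{Correct} is Algorithm~\ref{alg:correct}. It draws every sample from a pinning using the polynomial time sampler of Proposition~\ref{prop:slow}, and every estimate using Lemma~\ref{lem:estimable}(a), always with fresh randomness.

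\begin{algorithm}[ht]
\caption{$\tsc{Correct}(I,x)$.}\label{alg:correct}
Choose $i\in\{0,\dots,p-1\}$ uniformly\;
\While{true}{
 $\nu_0\leftarrow\mu_i$; $U_0\leftarrow\{v_{i+1},\dots,v_p\}$; draw $X_0\sim\nu_0$\;
 $b_0\leftarrow$ an unbiased estimate of $b^{(i)}$ of norm at most $2k/\kappa$\;
 \For{$j=1,\dots,t$}{
  draw a $\theta$-subset $S_j$ of $V$; $U_j\leftarrow V\setminus S_j$\;
  $\nu_j\leftarrow\mu$ conditioned to agree with $X_{j-1}$ on $S_j$; draw $X_j\sim\nu_j$\;
  $\hat\Lambda_j\leftarrow$ an unbiased estimate of $\Lambda(U_{j-1},X_{j-1},S_j)$ of norm at most $1/2$\;
  $b_j\leftarrow\hat\Lambda_jb_{j-1}$\;
 }
 draw $X'\sim\nu_t$; $\omega\leftarrow\ell_{b_t}(X_t)-\ell_{b_t}(X')$\;
 with probability $\frac12(1-p\lambda_i\omega/\epsilon)$, \Return $X_t$\;
}
\end{algorithm}

\subsection{Key ideas}
\subsubsection{Weights in place of coalescence}
We never certify that different trajectories have met, so the barrier of \cite{DLYZ25} does not apply. Instead, $\mu_{i+1}K^t-\mu_iK^t$ is represented by a signed weight $\omega$ on trajectories started from $\mu_i$, in the spirit of Bismut's derivative formula for diffusions. Mixing in a small amount of each $\mu_iK^t$ makes all weights nonnegative. For this, $\omega$ must be small on every trajectory. A bound on its variance, which is what a spectral gap naturally gives, would not suffice.

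\subsubsection{Erasure gives a small factor}
A change of color at $v$ affects the next step of $K$ only if $v\in S$, which has probability $\theta$. On that event, the effect is a linear perturbation of the pinning in which $v$ is left free. We may therefore charge it to the trajectories with $v\notin S$, at the price of a factor $\theta/(1-\theta)$. It remains to express a linear perturbation through local changes of color, with a loss that is bounded at every coloring and independent of $\theta$.

\subsubsection{Pinning only where the graph is dense}
To do this we pin vertices one at a time, as in the local-to-global method \cite{ALO20,CE22}, and follow the linear function along the way. A continuous analogue of this process underlies the Brownian transport map \cite{MS24}, and a degree-dependent pinning rule is used for a different purpose in \cite{BCF26}. Pinning every vertex would lose a power of $n$. We pin only in places that are still dense, and we stop when none remain. Any given vertex leaves the dense region quickly, and a duality argument turns this into a constant loss.

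\section{\tsc{SlowSampler} and \tsc{SparseSampler}}\label{sec:routines}
\subsection{\tsc{SlowSampler}}
We use Mizgerd's tree dynamics. Consider a graph in which some vertices are \emph{marked}, a proper coloring $\sigma$, and a pair of colors $\alpha$. An \emph{$\alpha$-tree} is a component of the subgraph induced on $\sigma^{-1}(\alpha)$ that is a tree and contains no marked vertex. To \emph{flip} it is to exchange the two colors on it. These flips split the colorings into Boolean cubes, with one coordinate for each $\alpha$-tree.

The characters $\chi_{\mc F}$ of such a cube are indexed by sets $\mc F$ of $\alpha$-trees. For $\mc F\ne\emptyset$, let $T_{\mc F}$ be a smallest tree in $\mc F$, with ties broken by a fixed order on vertex sets. Given a weight $w(T)$, which may depend on the cube, let $\mc M_\alpha[w]$ be the operator that on each cube multiplies $\chi_{\mc F}$ by $w(T_{\mc F})$ and annihilates constants. It is self-adjoint for the uniform measure. Put $\mc L_\alpha=\mc M_\alpha[1/|T|]$.

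\begin{theorem}[{\cite[Lemma~2.2]{Miz26}}]\label{thm:three}
Let $H$ be a $3$-colorable graph with an arbitrary set of marked vertices, and let $\partial_HT$ be the set of edges of $H$ leaving $T$. As operators on functions of the proper $3$-colorings of $H$,
\[\Big(\sum_\alpha\mc L_\alpha\Big)^2\succeq\sum_\alpha\mc M_\alpha\left[\frac{|T|+2-|\partial_HT|}{2|T|^2}\right].\]
\end{theorem}

In \cite{Miz26} the Fourier expansion also includes the signs of the other two-colored components. Summing these out by Parseval's identity gives the form above. None of the operators changes the color of a marked vertex, so the inequality also holds on the colorings with prescribed colors at the marked vertices.

Given an instance, form $G^+$ by attaching to each $v$ one marked leaf of prescribed color $c$ for every $c\in[k]\setminus L(v)$. The colorings of $G^+$ with these prescribed colors correspond to $\Omega$, and $\deg_{G^+}(v)\le k-s$ for $v\in V$. The $\alpha$-trees of $G^+$ are the two-colored tree components in $G$ all of whose lists contain $\alpha$. Let $\mc L=\sum_\alpha\mc L_\alpha$, acting on functions on $\Omega$.

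The next lemma extends \cite[Theorem~2.1]{Miz26} to lists and to slack $1$. The computation is Mizgerd's. The connectivity argument is a version for trees of the lifting argument of Las Vergnas and Meyniel \cite{LM81}.

\begin{lemma}\label{lem:gap}
For every instance with slack $s\ge1$ and every $f$, we have $\Var_\mu f\le(2/s)\langle f,\mc Lf\rangle_\mu$.
\end{lemma}
\begin{proof}
We show that $\mc L^2\succeq(s/2)\mc L$ and that the kernel of $\mc L$ consists of the constants.

For disjoint pairs $\alpha,\beta$, the positive semidefinite operators $\mc L_\alpha,\mc L_\beta$ commute, so $\mc L_\alpha\mc L_\beta\succeq0$. Each pair lies in $k-2$ triples $\Gamma$ of colors, and two distinct intersecting pairs lie in exactly one. Hence
\[\mc L^2\succeq\sum_\Gamma\Big(\sum_{\alpha\subset\Gamma}\mc L_\alpha\Big)^2-(k-3)\sum_\alpha\mc L_\alpha^2.\]
For each $\Gamma$, condition on the set $\sigma^{-1}(\Gamma)$ and on the colors outside it, and apply Theorem~\ref{thm:three} to $H=G^+[\sigma^{-1}(\Gamma)]$. Every edge of $G^+$ leaving an $\alpha$-tree $T$ is counted for exactly one $\Gamma\supset\alpha$. Thus $\mc L^2\succeq\sum_\alpha\mc M_\alpha[w]$, where
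\[w(T)=\frac{(k-2)(|T|+2)-|\partial_{G^+}T|-2(k-3)}{2|T|^2}=\frac{\sum_{v\in T}(k-\deg_{G^+}v)}{2|T|^2}\ge\frac{s}{2|T|}.\]
Here we used $\sum_{v\in T}\deg_{G^+}v=|\partial_{G^+}T|+2(|T|-1)$. This proves the first claim.

A function in the kernel is invariant under flips, so it suffices to show that flips connect $\Omega$. We induct on $|V|$. Fix a vertex $v$. Two colorings that differ only at $v$ are related by the flip of the tree $\{v\}$. It is therefore enough to show that any flip of a $\{c,c'\}$-tree $T$ in $G-v$ can be carried out by flips in $G$, allowing the color of $v$ to change.

If $\sigma(v)\notin\{c,c'\}$, or if $v$ has no neighbor in $T$, we flip $T$. Otherwise, say $\sigma(v)=c$, so that $v$ has a neighbor of color $c'$ in $T$. If $v$ has an available color other than $c$, that color is not $c'$; we recolor $v$ with it and flip $T$. If it has none, then $|L(v)|\ge\deg(v)+1$ forces the neighbors of $v$ to have distinct colors, all in $L(v)$. In this case $c'\in L(v)$ and $T\cup\{v\}$ is a $\{c,c'\}$-tree, which we flip.
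\end{proof}

\begin{proposition}\label{prop:slow}
There is an algorithm \tsc{SlowSampler} which, for every instance with slack at least $1$, returns a sample from $\mu$ in expected time $n^2k^3(\log nk)^{O(1)}$, with absolute constants. In particular, Theorem~\ref{thm:poly} holds.
\end{proposition}
\begin{proof}
We follow \cite{GLMP24}. Consider the chain that picks a uniform pair $\alpha$ and a threshold $J\in[n]$ with $\Pb(J\ge j)=1/j$, and then flips each $\alpha$-tree of size at most $J$ independently with probability $1/2$. A step takes time $nk(\log nk)^{O(1)}$. The transition matrix is $\mathrm{Id}-\mc L/\binom k2$. It is positive semidefinite, and by Lemma~\ref{lem:gap} its spectral gap is at least $k^{-2}$. So the law $\pi$ of the chain after $\tau$ steps from a greedy coloring satisfies $\pi\le(1+k^ne^{-\tau/k^2})\mu$ pointwise.

Let $\eta=k^{-an}$ for a large absolute constant $a$, and choose $\tau=O(k^2n\log k)$ so that $\pi\le(1+\eta)\mu$. With probability $1-\eta$, run the chain and return its state. Otherwise, compute $\pi$ exactly and sample from the probability distribution $(\mu-(1-\eta)\pi)/\eta$. The second branch takes expected time $(ak^n\tau)^{O(1)}$, which is $O(1/\eta)$ if $a$ is large enough.
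\end{proof}

The same gap bounds the variance of linear functions. For a pinning $\nu$, define the \emph{influence matrix} $\Psi_\nu$ by
\[(\Psi_\nu b)_v(c)=\E_\nu[\ell_b\mid X_v=c]-\E_\nu\ell_b\]
if $\nu(X_v=c)>0$, and by $0$ otherwise. Its rows and columns at pinned vertices vanish.

\begin{lemma}\label{lem:influence}
For every pinning $\nu$ of an $r$-instance, $\Psi_\nu$ is estimable and $\|\Psi_\nu\|\le C_0:=2r^2/\kappa$.
\end{lemma}
\begin{proof}
We may assume $\nu=\mu$. Each entry is a difference of two probabilities under pinnings, so it is estimable by Proposition~\ref{prop:slow}.

Let $\alpha=\{c,c'\}$. On an $\alpha$-cube, $\ell_b$ has degree at most one, and its coefficient at $T$ is $\frac12\sum_{v\in T}\pm(b_v(c)-b_v(c'))$. By Cauchy--Schwarz and \eqref{eq:marginal},
\[\langle\ell_b,\mc L_\alpha\ell_b\rangle_\mu\le\frac14\sum_v\mu(X_v\in\alpha)\big(b_v(c)-b_v(c')\big)^2\le\frac1s\sum_v\big(b_v(c)^2+b_v(c')^2\big).\]
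Summing over $\alpha$ and applying Lemma~\ref{lem:gap} gives $\Var_\mu\ell_b\le2k\|b\|^2/s^2$. So the covariance matrix of the indicators $\one[X_v=c]$ has norm at most $2r^2/k$. The matrix $\Psi_\mu$ is obtained by dividing each nonzero row of this matrix by $\mu(X_v=c)\ge\kappa/k$.
\end{proof}

\begin{remark}
When $s$ is large in terms of $r$, the Poincar\'e inequality of \cite[Theorem~3.1]{BCF26} also yields Lemma~\ref{lem:influence}, with a different constant, and a polynomial time exact sampler. These are our only uses of Theorem~\ref{thm:three}.
\end{remark}

\subsection{\tsc{SparseSampler}}
At the bottom of the recursion, we implement the recursion of Gamarnik and Katz \cite{GK12} with coins. A Bernoulli factory for division was used for colorings in \cite{LWY26}. What we need here is a bound in terms of paths, which tolerates occasional vertices of high degree.

\begin{lemma}\label{lem:sparse}
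There are an algorithm \tsc{SparseSampler} and a constant $C_*=C_*(r)$ satisfying (P1).
\end{lemma}
\begin{proof}
We define, by induction on $|V|$, a procedure $\tsc{Avail}(v,c)$ that flips a coin of bias $q(v,c)$. Let $u_1,u_2,\dots$ be the neighbors of $v$. Let $I_i$ be the instance on $G-v$ in which $c$ is deleted from the lists of $u_1,\dots,u_{i-1}$. Then
\[q(v,c)=\prod_i\big(1-\mu_{I_i}(X_{u_i}=c)\big).\]
Each $I_i$ has slack $s$, and in it the list of $u_i$ exceeds its degree by at least $s+1$. It suffices to flip a coin of bias $\mu_{I_i}(X_u=c)$ for $u=u_i$ and $c\in L(u)$.

Working in $I_i$, put $\beta=\frac1k\sum_{c'\in L(u)}q(u,c')$. Since $k\beta$ is an expected number of available colors, $(s+1)/k\le\beta\le1$. To flip a coin of bias $\beta$, choose $c'\in[k]$ uniformly, return $0$ if $c'\notin L(u)$, and otherwise call $\tsc{Avail}(u,c')$. Let $\gamma=2(s+1)/(3k)$, which lies in $[2/(3r),2/3]$. By \eqref{eq:marginal},
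\[\mu_{I_i}(X_u=c)=\frac{3}{2(s+1)}\cdot q(u,c)\cdot\frac\gamma\beta,\qquad\frac\gamma\beta=\sum_{j\ge0}\gamma(1-\gamma)^j\Big(\frac{1-\beta}{1-\gamma}\Big)^j.\]
Since $\beta\ge3\gamma/2$, we have $(1-\beta)/(1-\gamma)\le1-\gamma/2$, so Lemma~\ref{lem:factory} provides coins of this bias. Flipping a geometric number of them, and returning $1$ if all are heads, gives a coin of bias $\gamma/\beta$. This uses $O(1)$ coins of bias $\beta$ in expectation.

We flip the coin of bias $3/(2(s+1))$ first, and flip the other two only if it shows heads. Thus $\tsc{Avail}(v,c)$ makes at most $C_*/s$ expected calls at each neighbor of $v$, all within $G-v$. We store each list by its set of deleted colors, and undo deletions on return. Then the other work in a call takes expected time $(\Delta+1)(\log nk)^{O(1)}$. By induction and Wald's identity, the total expected time is at most this quantity multiplied by the sum of $(C_*/s)^{\text{length}}$ over the paths starting at $v$.

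To sample $X_v$, propose uniform colors $c\in[k]$ until $c\in L(v)$ and $\tsc{Avail}(v,c)=1$. Each proposal succeeds with probability at least $s/k\ge1/r$, and the accepted color has the correct law by \eqref{eq:marginal}. Now pin $v$ and continue with the next vertex. Pinning creates no new paths, so (P1) follows.
\end{proof}

\section{Analysis of \tsc{Correct}}\label{sec:analysis}
We first prove Proposition~\ref{prop:transfer}. Choose integers, depending only on $r$, by
\begin{equation}\label{eq:constants}
4^{p_0-1}\ge1600r^4,\qquad m=12p_0C_0,\qquad s_0=80rm.
\end{equation}
The constant $\theta$ is chosen last. We call certain vertex sets \emph{obstructions}, as follows.
\begin{itemize}
\item \emph{Small slack} ($s<s_0$, so $k<rs_0$). Put $d=m$. An obstruction is a connected set of $d+1$ vertices.
\item \emph{Large slack} ($s\ge s_0$). Put $d=\lfloor s/(80r)\rfloor$. An obstruction is a vertex together with $d$ of its neighbors.
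\end{itemize}
In both cases $d\ge m$, and each vertex lies in at most $C_1^d$ obstructions, where $C_1=C_1(r)\ge1$. Indeed, in the first case there are at most $k^{2d}$, by walking around a spanning tree. In the second there are at most $(d+1)\binom kd\le(2ek/d)^d$, and $k/d\le160r^2$.

\subsection{Pinning away the obstructions}\label{sub:pin}
For $U\subseteq V$, let $R(U)$ be the union of the obstructions contained in $U$; we call its vertices \emph{active}. The set $R(U)$ can be computed in polynomial time, from the component sizes or the degrees of $G[U]$.

Start from $W_0=U$. While $R_j:=R(W_j)$ is nonempty, remove a uniformly random vertex of $R_j$ to obtain $W_{j+1}$. Let $W=W_J$ be the final set, which contains no obstruction. We call this the \emph{removal process}. It does not look at any colors. The sets $R_j$ decrease strictly, and $n_j:=|R_j|>d\ge2C_0$ for $j<J$.

For $x\in\Omega$, let $\nu^{(j)}$ be $\mu$ conditioned to agree with $x$ outside $W_j$. Let $\Pi_j$ be the projection onto the coordinates $R_j\times[k]$, and put
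\[Q_j=\big(\mathrm{Id}-\Pi_j\Psi_{\nu^{(j)}}/n_j\big)^{-1},\qquad Q=Q_{J-1}\cdots Q_0.\]
By Lemma~\ref{lem:influence},
\begin{equation}\label{eq:Q}
\|Q_j-\mathrm{Id}\|\le2C_0/n_j,\qquad Q_j-\mathrm{Id}=\Pi_j(Q_j-\mathrm{Id}).
\end{equation}

\begin{lemma}\label{lem:pin}
Let $\nu$ be a pinning with free set $U$, and take $x=X\sim\nu$ independently of the removal process. Then $\Cov_\nu(g,\ell_b)=\E\,\Cov_{\nu^{(J)}}(g,\ell_{Qb})$ for all $g$ and $b$.
\end{lemma}
\begin{proof}
Suppose $J\ge1$, and let $b'=Q_0b$. For each $v\in R_0$, the law of total covariance gives
\[\Cov_\nu(g,\ell_{b'})=\E\,\Cov_\nu(g,\ell_{b'}\mid X_v)+\Cov_\nu\big(g,\E_\nu[\ell_{b'}\mid X_v]\big).\]
Average over $v\in R_0$. The last term becomes $\Cov_\nu(g,\ell_{\Pi_0\Psi_\nu b'/n_0})$. Since $b'-\Pi_0\Psi_\nu b'/n_0=b$, we obtain $\Cov_\nu(g,\ell_b)=\E\,\Cov_{\nu^{(1)}}(g,\ell_{Q_0b})$. Now iterate.
\end{proof}

The norm of $Q$ may be as large as a power of $n$. We measure its growth locally, by
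\[w_v=\prod_{j:\,v\in R_j}(1+2C_0/n_j)\qquad(v\in V).\]

\begin{lemma}\label{lem:growth}
We have $\E w_v^{3p_0}=O(1)$, uniformly in $U$ and $v$. Moreover, for every outcome of the removal process, every $x$ and $b$, and every nonnegative $y\in\R^V$,
\begin{equation}\label{eq:growth}
\langle y,|Qb|\rangle\le2\|b\|\Big(\sum_vw_v^3y_v^2\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Give the vertices independent Poisson clocks of rate $1$, and remove a vertex if its clock rings while it is active. This realizes the removal process in continuous time. Given the sequence $(W_j)$, the holding times are independent exponentials with rates $n_j$.

Let $\tau_v$ be the total time for which $v$ is active. If $\tau_v>\tau$, then $v$ lies in an obstruction whose vertices have all been active throughout $[0,\tau]$. None of their clocks has rung, so $\Pb(\tau_v>\tau)\le(C_1e^{-\tau})^d$. With $\lambda=6p_0C_0\le d/2$, it follows that $\E e^{\lambda\tau_v}\le2C_1^\lambda$. On the other hand,
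\[w_v^{3p_0}\le\prod_{j:\,v\in R_j}e^{\lambda/n_j}\le\prod_{j:\,v\in R_j}(1-\lambda/n_j)^{-1}=\E[e^{\lambda\tau_v}\mid(W_j)].\]
This proves the first assertion.

For the second, let $a_j=\prod_{i<j}(1+2C_0/n_i)$. By \eqref{eq:Q}, $Qb-b$ is a sum over $j<J$ of vectors supported on $R_j$, of norm at most $(a_{j+1}-a_j)\|b\|$. Hence
\[\langle y,|Qb|\rangle\le\|b\|\Big(\|y\|+\sum_j(a_{j+1}-a_j)\|y_{R_j}\|\Big),\]
where $y_{R_j}$ is the restriction of $y$ to $R_j$. We have $\sum_j(a_{j+1}-a_j)/(a_ja_{j+1})\le1$. So by Cauchy--Schwarz, the square of the sum over $j$ is at most
\[\sum_j(a_{j+1}-a_j)a_ja_{j+1}\|y_{R_j}\|^2=\sum_vy_v^2\sum_{j:\,v\in R_j}(a_{j+1}-a_j)a_ja_{j+1}\le\sum_vw_v^3y_v^2.\]
The last step holds because the indices $j$ with $v\in R_j$ form an initial segment, and $a_{j+1}\le w_v$ for each of them. Finally, $w_v\ge1$ bounds the term $\|y\|$.
\end{proof}

\subsection{Free sets without obstructions}
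Once the obstructions are gone, a linear function splits into pieces that each have mean zero on a small block.

\begin{lemma}\label{lem:terminal}
Let $\nu$ be a pinning whose free set $W$ contains no obstruction. There are a partition of $W$ into blocks $P$ of size at most $m$, depending only on $W$, and functions $h_P^b$ on the support of $\nu$, linear in $b$, with the following properties.
\begin{enumerate}[(a)]
\item $\ell_b-\E_\nu\ell_b=\sum_Ph_P^b$, and $\E_\nu[h_P^b\mid X_{V\setminus P}]=0$.
\item For every $x$ in the support of $\nu$ and every $v\in P$,
\[\Big(\sum_{c\in A_v(x)}h_P^b(x^{v\to c})^2\Big)^{1/2}\le\sum_{i\ge0}(M_i|b|)_v.\]
Here the $M_i$ are symmetric $V\times V$ matrices depending on $W$ but not on the pinned colors. They satisfy $0\le M_i\le\bar M_i$ entrywise, for matrices $\bar M_i$ that do not depend on $W$. For a constant $C_2=C_2(r)$,
\[\|M_i\|\le C_28^{-i},\qquad\|\bar M_i\|\le C_2(10r^2)^i.\]
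\item If $b$ is a standard basis vector, then $h_P^b(x)$ is estimable.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $W\ne\emptyset$. Write $\mathsf A_G$ and $\mathsf D_G$ for the adjacency and degree matrices of $G$.

\medskip\noindent\textbf{Case 1: small slack.} The blocks are the components of $G[W]$. They have size at most $m$ and are independent under $\nu$. Let $h_P^b$ be $\sum_{u\in P}b_u(x_u)$ minus its mean. Then (a) is clear, and $h_P^b$ can be computed exactly because $k$ and $m$ are bounded. Also $|h_P^b|\le2\sum_{u\in P}\|b_u\|$. So (b) holds with $M_0=\bar M_0=2\sqrt k(\mathrm{Id}+\mathsf A_G)^m$ and $M_i=\bar M_i=0$ for $i\ge1$.

\medskip\noindent\textbf{Case 2: large slack.} Now $G[W]$ has maximum degree less than $s/(80r)$. The blocks are singletons. For $v\in W$, let $\Av_v$ average a function over the available colors at $v$, and define the seminorm
\[\partial_v(\varphi)=\max_x\min_{z\in\R}\Big(\sum_{c\in A_v(x)}(\varphi(x^{v\to c})-z)^2\Big)^{1/2},\]
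where $x$ ranges over the support of $\nu$. The minimum is attained at $z=\Av_v\varphi(x)$. Clearly $\partial_v(\ell_b)\le\|b_v\|$ and $\partial_v(\Av_v\varphi)=0$. If $u\ne v$ is not adjacent to $v$, then $\partial_v(\Av_u\varphi)\le\partial_v(\varphi)$ by convexity. We claim that for adjacent $u,v\in W$,
\begin{equation}\label{eq:edge}
\partial_v(\Av_u\varphi)\le\partial_v(\varphi)+\frac{5r}s\big(\partial_u(\varphi)+\partial_v(\varphi)\big).
\end{equation}

To prove this, fix the colors outside $\{u,v\}$. Let $A$ and $B$ be the sets of colors available to $v$ and $u$ when the edge $uv$ is ignored. Both have between $s+1$ and $k$ elements. Write $\varphi(c,e)$ for the value of $\varphi$ when $v$ has color $c\in A$ and $u$ has color $e\in B\setminus\{c\}$. Let $\psi(c)$ be the mean of $\varphi(c,\cdot)$ over $B\setminus\{c\}$; this is the value of $\Av_u\varphi$. Let $z(e)$ be the mean of $\varphi(\cdot,e)$ over $A\setminus\{e\}$.

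Fill in the diagonal by setting $\varphi(c,c)=z(c)$ for $c\in A\cap B$. Then every $\varphi(\cdot,e)$ is within $\partial_v(\varphi)$ of a constant in $\ell^2(A)$. So the same holds for their average $\tilde\psi=|B|^{-1}\sum_{e\in B}\varphi(\cdot,e)$. Put $F(c,e)=\psi(c)-z(e)$. We have $\psi(c)-\tilde\psi(c)=F(c,c)/|B|$ for $c\in A\cap B$, and $\psi(c)=\tilde\psi(c)$ for the other $c\in A$.

For $c\ne e$, write $F(c,e)=(\psi(c)-\varphi(c,e))+(\varphi(c,e)-z(e))$. The triangle inequality gives
\[\sum_{c\ne e}F(c,e)^2\le k\big(\partial_u(\varphi)+\partial_v(\varphi)\big)^2.\]
For distinct $c\in A\cap B$, $c'\in A$, and $e\in B$, we have $F(c,c)=F(c,e)+F(c',c)-F(c',e)$. Square this and sum over all such triples. Each $c$ occurs in at least $s(s-1)\ge s^2/2$ triples, and each off-diagonal entry occurs at most $k$ times in each of the three positions. Hence
\[\frac{s^2}2\sum_{c\in A\cap B}F(c,c)^2\le9k^2\big(\partial_u(\varphi)+\partial_v(\varphi)\big)^2.\]
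Since $\sqrt{18}\,k/s\le5r$ and $|B|\ge s$, the function $\psi$ is within the right side of \eqref{eq:edge} of a constant in $\ell^2(A)$. Restricting to $A\setminus\{x_u\}$ only decreases this distance, which proves \eqref{eq:edge}.

Let $\mc P=|W|^{-1}\sum_{v\in W}\Av_v$ be the Glauber dynamics, which is ergodic because $s\ge2$. Let $M=\frac{5r}s(\mathsf D_{G[W]}+\mathsf A_{G[W]})$, extended by zeros to $V\times V$, so that $\|M\|\le1/8$. By the bounds above, the vector $\partial=(\partial_v)_{v\in W}$ satisfies, entrywise on $W$,
\begin{equation}\label{eq:dobrushin}
\partial(\mc P^j\ell_b)\le\Big(\mathrm{Id}-\frac{\mathrm{Id}-M}{|W|}\Big)^j|b|.
\end{equation}
Define
\[\varphi=\frac1{|W|}\sum_{j\ge0}(\mc P^j\ell_b-\E_\nu\ell_b),\qquad h_{\{v\}}^b=\varphi-\Av_v\varphi.\]
Then $\sum_vh_{\{v\}}^b=|W|(\mathrm{Id}-\mc P)\varphi=\ell_b-\E_\nu\ell_b$, which gives (a). Summing \eqref{eq:dobrushin} gives $\partial(\varphi)\le\sum_iM^i|b|$. So (b) holds with $M_i=M^i$ and $\bar M_i=(\frac{5r}s(\mathsf D_G+\mathsf A_G))^i$.

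For (c), write $h_{\{v\}}^b(x)=|W|^{-1}\sum_j(\mathrm{Id}-\Av_v)\mc P^j\ell_b(x)$. The terms with $j<j_0$ have bounded unbiased estimates, obtained by simulating the chain. By \eqref{eq:dobrushin}, the remaining tail has absolute value at most $2e^{-j_0/(2n)}$. It can be computed exactly, by linear algebra, in time $(k^nj_0)^{O(1)}$. Choose a polynomial $j_0$ and an integer $Z=k^{O(n)}$ such that this time is at most $Z$ and the tail is at most $1/Z$ in absolute value. With probability $1/Z$, compute the tail and add $Z$ times its value, randomly rounded, to the estimate.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer}}
Let $W$ contain no obstruction, let $x\in\Omega$, and let $S\subseteq V$. Take the functions $h_P^b$ from Lemma~\ref{lem:terminal}, for $\mu$ conditioned to agree with $x$ outside $W$. Fix an order on $V$. For $v$ in a block $P$, let $P_{\ge v}=\{u\in P:u\ge v\}$. Define a matrix $\Xi=\Xi(W,x,S)$ by
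\begin{equation}\label{eq:Xi}
(\Xi b)_v(c)=\frac{\theta}{(1-\theta)^{|P_{\ge v}|}}\cdot\frac{h_P^b(x^{v\to c})}{|A_v(x)|\;\mu^{x_S}(X_v=c)}
\end{equation}
if $v\in W$, $S\cap P_{\ge v}=\emptyset$, and $c\in A_v(x)$. All other entries of $\Xi b$ are $0$. Finally, set
\[\Lambda(U,x,S)=\E\big[\Xi(W,x,S)\,Q\big],\]
where $x$ and $S$ are fixed and the expectation is over the removal process started from $U$.

\begin{proof}[Proof of (T1)]
By Lemma~\ref{lem:pin}, it suffices to show the following. If $\nu$ has a free set $W$ without obstructions and $X\sim\nu$, then
\begin{equation}\label{eq:erase}
\Cov_\nu(Kf,\ell_b)=\E\,\Cov_{\mu^{X_S}}(f,\ell_{\Xi(W,X,S)b}).
\end{equation}
Indeed, $Q$ depends only on the removal process and on the colors outside $W$, so \eqref{eq:erase} can be applied conditionally with $Qb$ in place of $b$.

Write $f_S(x)=\mu^{x_S}(f)$, so that $Kf=\E_Sf_S$. By Lemma~\ref{lem:terminal}(a), the left side of \eqref{eq:erase} equals $\sum_P\E_\nu[h_P^b\,Kf]$. The function $\E_Sf_{S\setminus P}$ does not depend on the colors in $P$, so it is orthogonal to $h_P^b$. Restoring the vertices of $P$ in increasing order gives
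\begin{align*}
Kf-\E_Sf_{S\setminus P}&=\sum_{v\in P}\theta\,\E_S\big[f_{(S\setminus P_{\ge v})\cup\{v\}}-f_{S\setminus P_{\ge v}}\big]\\
&=\sum_{v\in P}\frac\theta{(1-\theta)^{|P_{\ge v}|}}\,\E_S\big[\one[S\cap P_{\ge v}=\emptyset]\,(f_{S\cup\{v\}}-f_S)\big].
\end{align*}
For $v\notin S$ and $c\in A_v(x)$, we have
\[(f_{S\cup\{v\}}-f_S)(x^{v\to c})=\frac{\Cov_{\mu^{x_S}}(f,\one[X_v=c])}{\mu^{x_S}(X_v=c)}.\]
Under $\nu$, the color of $v$ given all other colors is uniform on $A_v(X)$. So in $\E_\nu[h_P^b\,(f_{S\cup\{v\}}-f_S)]$ we may replace the integrand by its average over $X^{v\to c}$, $c\in A_v(X)$. Summing over $P$ and $v$ and comparing with \eqref{eq:Xi} gives \eqref{eq:erase}.
\end{proof}

\begin{proof}[Proof of (T2)]
Fix $U,x,S$. By \eqref{eq:marginal}, $|A_v(x)|\,\mu^{x_S}(X_v=c)\ge\kappa/r$ in \eqref{eq:Xi}. So Lemma~\ref{lem:terminal}(b) gives, entrywise,
\[|\Xi b|\le\vartheta\sum_iM_i|b|,\qquad\text{where }\vartheta=\frac{r\theta}{\kappa(1-\theta)^m}.\]
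Let $\phi\in\R^{V\times[k]}$ be a unit vector and put $z=|\phi|$. The point is that $z$ is fixed before the removal process is run. By the symmetry of $M_i$ and \eqref{eq:growth},
\[\langle\phi,\Xi Qb\rangle\le\vartheta\sum_i\langle M_iz,|Qb|\rangle\le2\vartheta\|b\|\sum_i\Big(\sum_vw_v^3(M_iz)_v^2\Big)^{1/2}.\]
For the vertices with $w_v^3\le4^i$, use the bound on $\|M_i\|$. For the others, use $w_v^3\le4^{-i(p_0-1)}w_v^{3p_0}$ and $M_iz\le\bar M_iz$, where $\bar M_iz$ is deterministic. This gives
\begin{align*}
\E\sum_vw_v^3(M_iz)_v^2&\le4^iC_2^264^{-i}+4^{-i(p_0-1)}C_2^2(10r^2)^{2i}\max_v\E w_v^{3p_0}\\
&=O(16^{-i}),
\end{align*}
by \eqref{eq:constants} and Lemma~\ref{lem:growth}. Taking expectations and applying Jensen's inequality, we find $\langle\phi,\Lambda b\rangle\le C_3\vartheta\|b\|$, where $C_3$ depends only on $r$. We choose a rational $\theta>0$ so small that $C_3\vartheta\le1/4$.
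\end{proof}

\begin{proof}[Proof of (T3)]
A marginal probability $a\ge\kappa/k$ of a pinning is estimable by Proposition~\ref{prop:slow}. So $1/a$ is estimable by Lemma~\ref{lem:estimable}(b), applied to the scalar $1-a$. Multiplying independent estimates and using Lemma~\ref{lem:terminal}(c), we see that $\Xi$ is estimable.

Each $Q_j$ is estimable by Lemmas~\ref{lem:influence} and~\ref{lem:estimable}(b). By \eqref{eq:Q} and Lemma~\ref{lem:estimable}(a), it has an unbiased estimate $\hat Q_j$ of norm at most $1+(2C_0+1)/n_j$. The $n_j$ are distinct integers in $[n]$, so
\[\|\hat Q_{J-1}\cdots\hat Q_0\|\le(en)^{2C_0+1}.\]
To estimate $\Lambda$, run the removal process and multiply independent estimates of $\Xi,Q_{J-1},\dots,Q_0$.
\end{proof}

\subsection{Putting everything together}
\begin{lemma}\label{lem:correct}
Let $\theta$ be as in Proposition~\ref{prop:transfer}. Let $\epsilon=(nk)^{-C_4}$ for a sufficiently large integer $C_4=C_4(r)$, and let $t=\lceil\log_2(4n^2k/(\kappa\epsilon))\rceil$. Then Algorithm~\ref{alg:correct} satisfies (P2).
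\end{lemma}
\begin{proof}
The required estimates exist by (T2), (T3), and Lemma~\ref{lem:estimable}. The only nonzero entry of $b^{(i)}$ is the reciprocal of a marginal, which is estimable as in the proof of (T3). Put $\pi_i=\mu_iK^t$, so that $\pi_0=\mu$ and $\pi_p=K^t(x,\cdot)$.

Consider one trial, that is, one pass through the outer loop, with $i$ fixed. The coloring $X_t$ has law $\pi_i$. Given the trajectory, $b_0,\hat\Lambda_1,\dots,\hat\Lambda_t$ are independent and unbiased. So \eqref{eq:start} and $t$ applications of (T1) give, for every $f$,
\begin{equation}\label{eq:weight}
\pi_{i+1}(f)-\pi_i(f)=\Cov_{\nu_0}(K^tf,\ell_{b^{(i)}})=\E\,\Cov_{\nu_t}(f,\ell_{b_t})=\E[f(X_t)\,\omega].
\end{equation}
In particular, $\E\omega=0$. Moreover, we always have
\[|\omega|\le2\sqrt n\,\|b_t\|\le4\sqrt n\,k\,2^{-t}/\kappa\le\epsilon/p.\]
Hence the acceptance probability lies in $[0,1]$ and has mean exactly $1/2$. By \eqref{eq:weight}, the output given $i$ has law
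\[\rho_i=\pi_i-\frac{p\lambda_i}\epsilon(\pi_{i+1}-\pi_i).\]
Since $\lambda_i=1-\epsilon(i+1)/p$, summation by parts gives
\[\sum_{i=0}^{p-1}\lambda_i(\pi_{i+1}-\pi_i)=(1-\epsilon)\pi_p+\frac\epsilon p\sum_{i=0}^{p-1}\pi_i-\pi_0.\]
This rearranges to $\mu=(1-\epsilon)\pi_p+\epsilon\cdot\frac1p\sum_i\rho_i$, which is the identity in (P2).

The expected number of trials is $2$. Each takes expected time $(nkt)^{O(1)}$, with an exponent that does not depend on $C_4$. Since $t=O(C_4\log nk)$, this is $O(1/\epsilon)$ once $C_4$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L(v)=[k]$ for all $v$, and $s=k-\Delta\ge1$. Let $C_*(2)$ be the constant of Lemma~\ref{lem:sparse} for $r=2$.

If $k\ge4C_*(2)\Delta$, then the input is a $2$-instance and $\mathrm{Paths}(G,C_*(2)/s)\le2n$. In this case \tsc{SparseSampler} alone has the required running time.

Otherwise $k=O(\Delta)$, and the input is an $r$-instance for $r=\lceil1+1/\delta\rceil$. Lemmas~\ref{lem:sparse} and~\ref{lem:correct} supply (P1) and (P2), and Lemma~\ref{lem:reduction} completes the proof.
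\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}
The statement one would most like is a perfect sampler with expected time $n(\Delta\log nk)^{O(1)}$, with an absolute exponent, for every $k\ge\Delta+1$. We have not proved this. Theorem~\ref{thm:poly} covers the whole range with an absolute exponent, but is quadratic in $n$. Theorem~\ref{thm:main} is nearly linear, but its exponent grows with $k/(k-\Delta)$. When this ratio is unbounded, we do not know the desired bound even for approximate sampling.

The loss comes from nesting. We use the contraction in Proposition~\ref{prop:transfer} for \emph{exact} block updates, and each level of exactness costs a factor of order $\log nk$. An analogue of the proposition for a chain that can be simulated directly, such as the tree dynamics, would remove the nesting. For fixed $\delta$, it also remains open whether the logarithmic factors can be avoided altogether.

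\appendix
\section{Proofs of Lemmas~\ref{lem:factory} and~\ref{lem:estimable}}\label{app:factory}
\begin{proof}[Proof of Lemma~\ref{lem:factory}]
This is the random walk method of Huber \cite{Hub16,Hub17}, with a cruder analysis. Put $y=ap$. We first obtain a coin of bias $y/(1+y)$ by repeating the following: with probability $1/(1+a)$ return $0$; otherwise flip the given coin, and return $1$ if it shows heads. This takes at most $1+a$ rounds in expectation.

We maintain an integer $i$, initially $1$, and aim to return $1$ with probability $y^i$. Since
\[y^i=\frac y{1+y}\,y^{i-1}+\frac1{1+y}\,y^{i+1},\]
we may decrease $i$ with probability $y/(1+y)$ and increase it otherwise. If $i$ reaches $0$, we return $1$.

Stage $j\ge0$ has $y\le1-\eta_j$, where $\eta_j=2^{-j}\eta$. It ends when $i$ reaches $i_j=2^j\lceil9/\eta\rceil$. We then return $0$, except with probability $(1+\eta_j/2)^{-i_j}\le e^{-3}$. In the exceptional case, we multiply $a$, and hence $y$, by $1+\eta_j/2$ and begin stage $j+1$. The new value of $y$ is at most $1-\eta_{j+1}$, and $a$ never exceeds $e$ times its initial value.

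The quantity $y^i$, set to $0$ when we return $0$, is a bounded martingale. In each step of the walk $i^2$ increases by at least $1$ in expectation, so stage $j$ has at most $i_j^2$ expected steps. It is reached with probability at most $e^{-3j}$. Thus the procedure terminates almost surely with the correct bias, and uses $O(a\sum_je^{-3j}4^j/\eta^2)=O(a/\eta^2)$ expected flips. The last coin of stage $j$ can be simulated by $i_j$ coins of bias $(1+\eta_j/2)^{-1}$. So all numbers in that stage have length polynomial in $j$ and the input length, which gives the bound on the work.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:estimable}]
(a) Let $D$ bound the dimensions of $M$, and let the integer $B\ge1$ bound the entries of its estimator. We may assume $\eta\le1$. Put $\xi=\eta/(2D)$. Let $Y$ be the average of $j_0$ independent estimates, and let $\mc B$ be the event $\|Y\|>\lambda+\eta/2$. This event can be decided in polynomial time, by testing a rational matrix for positive semidefiniteness. Markov's inequality for the squared Frobenius norm of $Y-M$ gives
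\[\Pb(\mc B)\le\frac{4D^2B^2}{j_0\eta^2}\le\frac{\xi}{2B}\]
for a suitable polynomial $j_0$.

For each entry $e$ and each sign, we can flip a coin of bias $\E[\max(\pm Y_e,0)\one_{\mc B}]/B\le\xi/(2B)$, using a fresh copy of $Y$. Lemma~\ref{lem:factory} with $a=B/\xi$ turns it into a bit $Z_e^\pm$ of mean $\E[\max(\pm Y_e,0)\one_{\mc B}]/\xi$. Set
\[\hat M=Y\one_{\mc B^c}+\xi(Z^+-Z^-).\]
Then $\E\hat M=\E Y=M$, and $\|\hat M\|\le\lambda+\eta/2+\xi D=\lambda+\eta$.

(b) Let $\eta=(1-\lambda)/3$ and $\zeta=\lambda+2\eta<1$. Note that $1/\eta$ is polynomially bounded, because $\lambda$ has $O(\log nk)$ bits. Draw $J$ with $\Pb(J\ge j)=\zeta^j$, and independent estimates $\hat M_1,\dots,\hat M_J$ from (a). The matrix
\[\sum_{j=0}^J\zeta^{-j}\hat M_1\cdots\hat M_j\]
has mean $(\mathrm{Id}-M)^{-1}$ and norm at most $\sum_j((\lambda+\eta)/\zeta)^j\le1/\eta$. Given $J$, it is computed in expected time polynomial in $J$ and $nk$, and each fixed moment of $J$ is polynomially bounded. Random rounding finishes the proof.
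\end{proof}

\end{document}
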